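\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Flip}{Flip}
\newcommand{\eps}{\epsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}

\title{Beating Factor 2 for Robust $k$-Center in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Robust $k$-Center asks for $k$ congruent disks of minimum radius that cover all but $m$ of $n$ given points. The best published approximation ratio in the Euclidean plane is $2$, the same as in general metrics. We give a deterministic polynomial-time $(2-\eps)$-approximation for an absolute constant $\eps>0$. It works for all $k$ and $m$ and violates neither budget. The algorithm is a local search whose moves may be arbitrarily long chains of nearly tangent disks. Its analysis rests on a structure theorem: two locally optimal solutions differ only along such chains, except at places that can be charged to unused radius or to outliers that a small shift would cover.
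\end{abstract}

\section{Introduction}

We give an approximation ratio strictly below $2$ for $k$-Center with outliers in the Euclidean plane. Noise distorts every center-based objective, and $k$-Center most of all, since one stray point can determine its value.

\paragraph{Robust Clustering}
The standard remedy, due to~\cite{CKMN}, lets a solution discard $m$ points. Given a multiset $X\subset\mathbb R^2$ of $n$ points, \emph{robust $k$-Center} asks for a set $Z\subset\mathbb R^2$ of $k$ centers minimizing
\[
\min_{L\subseteq X,\ |L|=m}\ \max_{x\in X\setminus L}\operatorname{dist}(x,Z).
\]
This is the limit $z\to\infty$ of the $(k,z,m)$-robust clustering problem of Huang, Jiang, Lou and Wu~\cite{HJLW}. Their coresets, and those for $k$-Center~\cite{BBM}, shrink the input at almost no loss and with both budgets intact. The quality of the final clustering is then decided by the algorithm that runs on the coreset.

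\paragraph{The Factor 2}
Without outliers, ratio $2$ has been known since 1985~\cite{Gon,HS}, and it is optimal in general metrics unless P$=$NP. With outliers, ratio $3$~\cite{CKMN} was improved to $2$~\cite{CGK}. In the plane, the known hardness threshold is $1.822$~\cite{FG}; see~\cite{BE,Koz} for this gap. The $2$-approximations move a center from the middle of a cluster to an arbitrary point of it, which can double the radius even on a line. Can planar geometry be used to do better, without extra centers or extra outliers?

\subsection{Our contributions}

\begin{theorem}\label{thm:intro}
There is an absolute constant $\eps>0$ and a deterministic algorithm, polynomial in the input size for all $k$ and $m$, that computes a $(2-\eps)$-approximation for robust $k$-Center in the Euclidean plane, with at most $k$ centers and at most $m$ outliers.
\end{theorem}

A coreset makes the dependence on $n$ linear.

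\begin{corollary}
Ratio $2-\eps/2$ is achievable with $O(n(k+m))+(k+m)^{O(1)}$ operations.
\end{corollary}
\begin{proof}
Farthest-first traversal~\cite{Gon} with $k+m$ centers covers $X$ with some radius $\rho$ at most twice the optimum. If $\rho>0$, snap the points to a grid of width $\eps\rho/100$. This leaves $O(k+m)$ locations. Capping multiplicities at $m+1$ does not change which solutions are feasible. Apply Theorem~\ref{thm:intro}.
\end{proof}

The result is qualitative. We do not compute $\eps$, and the degree of the polynomial is very large. The proof uses the plane in an essential way, and we make no claim in higher dimensions.

\subsection{Technical Overview}

Scale the optimal radius to $1$. We keep most disks at radius $1$ and charge a small penalty for each \emph{large} disk, of radius $2-\eps$. A unit disk can later grow in one direction and absorb a touching unit disk, except for a tiny cap at the far end.

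Local search with planar separators~\cite{MR,CH} compares two solutions through a graph of their overlaps. It loses a small fraction of the number of vertices, and we can afford no loss. We contract the long paths of the graph and pay for the remaining loss from slack.

\paragraph{Handling Chains}
Long chains of nearly tangent disks, such as the wires of~\cite{FG}, gain nothing from radius $2-\eps$. We show that a chain can be traced from one end by a deterministic rule. A move can therefore shift a whole chain.

\paragraph{Handling Junctions}
Where the graph branches, a disk can absorb a neighbor and release the cap that another chain needs. We prove that a region with many branchings always contains an improvement for one of the two solutions (Lemma~\ref{lem:structure}). The main difficulty is that a chain may return to touch the disk that should help it. A planar inequality (Lemma~\ref{lem:plane}) resolves this case.

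\paragraph{Handling Outliers}
The two solutions cover different points, so shifting a chain has a price. We give a small credit to outliers near a unit disk, as in non-oblivious local search~\cite{KMSV}. A final enlargement collects more than this credit, and the difference is our second source of slack. We price disks by a Lagrange multiplier and mix two solutions, following~\cite{JV}, with a star rounding in the spirit of~\cite{LS}. Balanced swaps, as in~\cite{CDRS}, remove the last additive error.

\subsection{Other Related Work}

\paragraph{Euclidean $k$-Center}
Ratio $1+\delta$ is achievable in time superpolynomial in $k$~\cite{AP,BFM}, or with $(1+\delta)k$ disks~\cite{HM,GKS}. When centers must be input points, the planar hardness threshold is about $1.93$~\cite{Chen}.

\paragraph{Other Robust Objectives}
For Euclidean $k$-Supplier, the metric ratio $3$ was improved to $1+\sqrt3$~\cite{NSS}, also with outliers~\cite{ASW}. For $k$-Median and $k$-Means with outliers in fixed dimension, local search gives ratio $1+\delta$ with $(1+\delta)k$ centers~\cite{FKRS}.

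\section{Preliminaries}

Let $\eps$ be a sufficiently small constant and put $R=2-\eps$, $\tau=\eps^{1/3}$ and $\eta=\eps^{1/7}$. The notation $o(1)$ refers to $\eps\to0$. We write $B(x,\rho)$ for a closed disk.

\paragraph{Solutions}
Let $\mathcal C$ consist of the centers of the smallest disks enclosing at most three input points. Any disk can be recentered in $\mathcal C$ without losing input points, and we do so silently when adding a disk to a solution. A \emph{cell} $u$ is a disk with center $c_u\in\mathcal C$. It is \emph{small} if its radius is $1$ and \emph{large} if its radius is $R$. Distances between cells are distances between centers.

A \emph{solution} $\cS$ is a multiset of cells with an assignment of each covered point to one cell containing it. Let $X_u$ be the points assigned to $u$. We write $s(\cS)$, $\ell(\cS)$ and $\cov(\cS)$ for the numbers of cells, large cells and covered points. The \emph{halo} consists of the uncovered points within distance $2.95$ of the center of a small cell, and $h(\cS)$ is its size. Each halo point is given one such cell as its \emph{sponsor}.

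Let $K_0$ unit disks suffice to cover the $3$-neighborhood of a unit square. If a unit square contains more than $K_0$ centers, replace $K_0+1$ of these cells by such disks. This decreases $s$, does not increase $\ell$, and decreases neither $\cov$ nor $\cov+h$. We apply this rule exhaustively to every solution. So, for an absolute constant $\Delta$, a disk of radius $10$ contains at most $\Delta$ centers of a solution.

\begin{lemma}\label{lem:halo}
Given $\cS$, one can find $s(\cS)$ disks of radius $R$ that cover at least $F(\cS):=\cov(\cS)+h(\cS)/100$ points.
\end{lemma}
\begin{proof}
For a small cell $u$, take $100$ disks of radius $R$ with centers equally spaced on the circle of radius $1-\eps$ around $c_u$. Each contains $u$, and together they cover $B(c_u,2.95)$. Use the one containing the most points sponsored by $u$.
\end{proof}

\paragraph{Pins}
For small cells $v,u$, let $f(v,u)$ be the unit vector from $c_v$ toward $c_u$ (arbitrary if they coincide). For $\alpha\in\{0,\tau\}$ define the \emph{pin} and the \emph{far point}
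\[
D_\alpha(v,u)=B\big(c_v+(1-\eps-\alpha)f(v,u),R\big),\qquad y(v,u)=c_u+f(v,u).
\]
Note that $D_\alpha(v,u)\supseteq B(c_v,1+\alpha)$.

\begin{lemma}\label{lem:pin}
The following hold for small cells.
\begin{enumerate}
\item[(a)] If $|c_u-c_v|\le2$ and $x\in u\setminus D_\alpha(v,u)$, then $|c_u-c_v|\ge2-2\eps-\alpha$ and $|x-y(v,u)|=O(\sqrt{\eps+\alpha})$.
\item[(b)] Let $v,v'$ be within distance $2$ of $u$ and more than $2-2\eps$ apart. Then any pins of $v$ and $v'$ toward $u$ together cover $u$. Every point of $u$ is within $2.92$ of $c_v$ or $c_{v'}$.
\item[(c)] Let $w,u,u'$ be within distance $2$ of $v$ and pairwise more than $2-2\eps$ apart. Then $w\cap v\subseteq D_0(u,w)\cup D_0(u',w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The pin is centered at $c_u-bf$, where $f=f(v,u)$ and $b=|c_u-c_v|-1+\eps+\alpha$. Missing $x$ forces $b>1-\eps$. Also $R^2<1+b^2+2b\langle x-c_u,f\rangle$, so $\langle x-c_u,f\rangle\ge1-O(\eps+\alpha)$.

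By (a), a point missed by both pins in (b) would give $|c_v-c_{v'}|=o(1)$. For the remaining claims, compactness reduces us to $\eps=0$ with centers at least $2$ apart, provided the conclusions are strict. We use this observation.

$(*)$ Suppose $|x|\le1$, $|a|,|a'|\le2$, $|a-a'|\ge2$, and both $a,a'$ have squared distance at least $5+2\sqrt3$ from $x$. Then, up to rotation, $x=(-1,0)$ and $\{a,a'\}=\{(\sqrt3,\pm1)\}$.

Indeed, with $x=(-\beta,0)$ and $\beta\ge 0$, the first coordinates of $a,a'$ are at least $\sqrt3/\beta$. The part of $B(0,2)$ with first coordinate at least $\sqrt3$ has diameter $2$, attained only by its corners. Since $5+2\sqrt3<2.92^2$, this proves (b).

For (c), put $c_v=0$ and let $x\in w\cap v$. Let $z$ be the center of $D_0(u,w)$ and $d=|c_u-c_w|\ge 2$. Then
\[
|x-z|^2=(1-1/d)|x-c_u|^2+|x-c_w|^2/d-(d-1).
\]
If $|x-z|\ge2$, then $|x-c_u|^2\ge d+4+3/(d-1)\ge5+2\sqrt3$, with equality only if $d=1+\sqrt3$ and $|x-c_w|=1$. If the same holds for $u'$, then $(*)$ gives equality for both. So $c_w$ lies on the first axis at distance $1$ from $(-1,0)$. Then $d=2$ or $d>3$, a contradiction.
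\end{proof}

\begin{lemma}\label{lem:plane}
There is $\eta_0>0$ such that for unit vectors $e,f\in\mathbb R^2$ and $|c|\le2$, one of the following holds:
\[
|c+2e+3f|\le3-\eta_0,\quad |c+2e-f|\le3-\eta_0,\quad |c-e-f|\le2-\eta_0,\quad |c-e+f|\le2-\eta_0 .
\]
\end{lemma}
\begin{proof}
By compactness it suffices to prove strict inequalities with $\eta_0=0$. Suppose all four fail. Put $f=(0,1)$, $q=c-e$ and $b=c+2e$. Then
\[
|q|^2\ge3+2|q_2|,\qquad |b|^2\ge\max(8+2b_2,-6b_2),\qquad 2|q|^2+|b|^2=3|c|^2+6\le18 .
\]
Hence $2|q_2|+b_2\le2$ and $2|q_2|-3b_2\le6$. This gives $|b_2|\le2$, $|q_2|\le3/2$ and $|q_2|+|b_2|\le5/2$. It follows that $q_1^2\ge3$ and $b_1^2\ge5$. As $|b-q|=3$, the numbers $q_1,b_1$ have the same sign, say positive. From $2q_1+b_1=3c_1\le6$ we get $|b_1-q_1|<1$. Thus $|b-q|^2<1+25/4<9$, a contradiction.
\end{proof}

\begin{theorem}[\cite{KPR}]\label{thm:kpr}
Given a planar graph $G$ with nonnegative edge weights and $\delta>0$, one can delete edges of at most a $\delta$ fraction of the total weight, in polynomial time, so that vertices in the same remaining component are at distance $O(1/\delta)$ in $G$.
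\end{theorem}

\section{An Algorithm for Robust $k$-Center}

The optimal radius is that of the smallest disk around at most three input points. Trying all such radii reduces Theorem~\ref{thm:intro} to the following statement.

\begin{theorem}\label{thm:main}
Let $\opt$ be the largest number of points of $X$ that $k$ unit disks can cover. Algorithm~\ref{alg} runs in polynomial time and returns at most $k$ disks of radius $R$ covering at least $\opt$ points.
\end{theorem}

We use absolute constants $\theta$ and $\gamma$ from Lemma~\ref{lem:structure}, then a much smaller $\kappa>0$, and finally a large integer $t$. The letter $K$ denotes constants independent of $\kappa$ and $t$. The letter $C$ denotes constants that may depend on $\kappa$ but not on $t$. Both may change from line to line. For a price $\lambda>0$, define
\[
U=\cov+\kappa h-\gamma\lambda\ell,\qquad \Psi=U-\lambda s,\qquad \psi=\cov-\lambda(s+2\gamma\ell),\qquad \sigma=\lambda\ell+h .
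\]
The search uses $\Psi$, the benchmark is $\psi$, and $\sigma$ measures slack.

\subsection{The Local Search}

\begin{definition}[Tracks and moves]
Let $u\in\cS$ be small and $z\in X_u$. Put $y=3z-2c_u$, and let $u'$ be the small cell whose center is nearest to $y$. Among the points of $X_{u'}$ within $\eta^{1/4}$ of $2c_{u'}-y$, let $z'$ be one with the most points of $X_{u'}$ within $\eta^{1/3}$ of it. We call $(u',z')$ the \emph{predecessor} of $(u,z)$, and $2z-c_u$ the \emph{link position} between them. A \emph{track} is a sequence of distinct cells obtained by taking predecessors. Any single cell is a track.

A \emph{move} removes at most $t$ tracks and adds at most $t$ arbitrary cells. Then, for each link position in turn, it adds the small cell centered within $0.02$ of that position that covers the most uncovered points.
\end{definition}

A track is determined by its start and its length, so there are $n^{O(t)}$ moves. The algorithm keeps a \emph{pool} with at most one solution for each signature $(s,\ell,\cov,h)$. Inserting a solution means storing it if its signature is new.

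\begin{algorithm}[ht]
\caption{Maximum coverage with enlarged disks}\label{alg}
\begin{algorithmic}[1]
\State initialize the pool with the empty solution
\Repeat
\State apply moves to pool members and insert the results, until no new signature appears
\State if a member with $s\le k$ covers $X$, return it
\State find $\lambda>0$ and maximizers $\cS^-,\cS^+$ of $\Psi$ in the pool with $s(\cS^-)\le k<s(\cS^+)$
\State insert the mixture of $\cS^-$ and $\cS^+$ given by Lemma~\ref{lem:mix}
\Until{the signature of the mixture was already present}
\State apply Lemma~\ref{lem:halo} to the member with $s\le k$ that maximizes $F$, and return the disks
\end{algorithmic}
\end{algorithm}

For $\lambda=2n$ the only maximizer is empty. For $\lambda=1/4$ every maximizer covers $X$. So Line 5 succeeds at one of the breakpoints between these values. There are polynomially many signatures, and hence the running time is polynomial. From now on the pool is closed under moves, and $\Psi^*$ is the maximum of $\Psi$ in it.

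\subsection{Comparing Two Solutions}

Fix solutions $\cS$ and $\cO$, called the two \emph{sides}. All definitions below are symmetric in the sides. The graph $\Gamma$ joins $u\in\cS$ and $v\in\cO$ when their \emph{lens} $X_u\cap X_v$ is nonempty. Its degrees are at most $\Delta$. The points of $X_u$ not covered by the other side are \emph{private}, and $\pr(u)$ is their number.

A cell is \emph{bad} if it is large, or if it is within $2-2\eps$ of another small cell of its side. Otherwise it is \emph{good}. A good cell with at least two good neighbors is \emph{inner}. By Lemma~\ref{lem:pin}(b), each private point of an inner cell lies in the halo of the other side, and we let a neighbor within $2.92$ sponsor it. Let $M_{\cS}$ and $M_{\cO}$ count the private points of inner cells on each side, and put $M=M_{\cS}+M_{\cO}$. Thus $M_{\cO}\le h(\cS)$.

A cell is \emph{regular} if it is good, has degree $2$, and both its neighbors are good of degree at most $2$. An edge is \emph{weak} if its lens has at most $\pr(u)$ points for a regular end $u$. Otherwise it is \emph{strong}. The \emph{weight} of an edge is the sum of $\pr$ over its inner ends, plus $\lambda$ if it is strong. Let $\Gamma'$ consist of the strong edges. The \emph{core} of a cell is the union of its strong lenses. A \emph{junction} is a cell of degree at least $3$ in $\Gamma'$.

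Consider a path $v_1u_1v_2\cdots u_rv_{r+1}$ of small cells in $\Gamma'$, with the $u_i$ on one side. Put $f_i=f(v_i,u_i)$ and $y_i=y(v_i,u_i)$. Let $D_i=D_0(v_i,u_i)$ if $u_i$ is a junction, and $D_i=D_\tau(v_i,u_i)$ otherwise. Let $Y_i$ be the part of the core of $u_i$ outside $D_i$. We say that $u_i$ is \emph{loose}, in this direction of the path, if
\[
Y_i=\emptyset\qquad\text{or}\qquad |c_{u_{i+1}}-y_i|\le3-\eta .
\]
Suppose that $u_i$ is not loose and $Y_i\subseteq B(c_{v_{i+1}},1+\tau)$. The latter is automatic if $u_i$ has degree $2$. By Lemma~\ref{lem:pin}(a), the triangle inequality for $y_i,c_{v_{i+1}},c_{u_{i+1}}$ is nearly tight. Hence, up to errors $O(\sqrt\eta)$,
\begin{equation}\label{eq:straight}
c_{v_i}=c_{u_i}-2f_i,\qquad c_{v_{i+1}}=c_{u_{i+1}}-2f_{i+1},\qquad y_i=c_{u_{i+1}}-3f_{i+1}.
\end{equation}

\begin{definition}[Lines and pieces]
A \emph{line cell} is a regular cell with no weak edge, no bad cell within distance $10$, and no other small cell of its side within distance $2.1$. A path of line cells is a \emph{line} if each side has a direction in which none of its cells on the path, except possibly the last, is loose. Start with single line cells, and merge two consecutive lines as long as their union is a line. The resulting lines and all remaining single cells are the \emph{pieces}.
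\end{definition}

\begin{definition}[Patches]
A \emph{patch} of $\cS$ of size $b$ removes at most $b$ groups of cells. Each group is a single cell or consists of the $\cS$-cells of a subpath of a line. The patch adds the $\cO$-cells between consecutive members of each group, and at most $b$ other cells. It may \emph{credit} points that it covers and $\cS$ does not. Its \emph{gain} is
\[
\#\text{credited}-\#\text{lost}-\lambda(\#\text{added}-\#\text{removed})-2\gamma\lambda\cdot\#\text{large added},
\]
where a point is \emph{lost} if it is assigned to a removed cell and lies in no added cell. A patch is \emph{saving} if its gain is at least $\theta\lambda$. Patches are \emph{independent} if their removed cells are disjoint and their credited points are disjoint.
\end{definition}

The next four lemmas are proved in Sections~\ref{sec:track}--\ref{sec:structure}.

\begin{lemma}[Patches are moves]\label{lem:track}
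Let a patch of size at most $t$ turn $\cS$ into $\cS'$. Some move produces a solution whose $s$ and $\ell$ are no larger and whose $\cov$ is no smaller than those of $\cS'$. Its $\cov+h$ is at least the number of points that are covered by $\cS'$, sponsored by a retained cell, or within $2.92$ of an added small center.
\end{lemma}

Let $N_b$ be the number of pieces in components of $\Gamma'$ that have more than $b$ pieces.

\begin{lemma}[Structure]\label{lem:structure}
There are absolute constants $K_1$ and $0<\gamma<\theta<1/10$ such that, for all $\cS,\cO$ and $\lambda$,
\[
N_{K_1}\le K\big(\ell(\cS)+\ell(\cO)+M/\lambda+r\big).
\]
Here $r$ is the largest number of independent saving patches of size $K_1$ on one side.
\end{lemma}

\begin{lemma}[Atoms]\label{lem:atoms}
For $\delta>0$ and $b\ge1$, one can find in polynomial time a set of \emph{cut edges} between pieces, of total weight $W\le\delta(\lambda N_b+M)$, with the following properties. Every component left in $\Gamma$, called an \emph{atom}, has at most $t(\delta,b)$ pieces, where $t(\delta,b)$ depends only on $\delta$ and $b$. No strong edge is cut in a component of $\Gamma'$ with at most $b$ pieces.
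\end{lemma}

\begin{lemma}[Mixing]\label{lem:mix}
There is an absolute constant $c_0>0$ such that the following holds for small enough $\kappa$. From $\cS^-,\cS^+$ as in Line 5, one can compute a solution $\cM$ with $s(\cM)\le k$ such that
\[
F(\cM)\ge\lambda k+\Psi^*+c_0\bar\sigma-C\lambda,\qquad U(\cM)\ge\lambda k+\Psi^*-K\bar\sigma-C\lambda ,
\]
where $\bar\sigma$ is a convex combination of $\sigma(\cS^-)$ and $\sigma(\cS^+)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

The integer $t$ is taken large enough for each of the finitely many uses below.

\begin{lemma}\label{lem:regret}
Let $\cS$ be in the pool, with $\Psi(\cS)\ge\Psi^*-A\lambda$ for a constant $A\ge0$ independent of $t$. Then $\cS$ has at most $K(\kappa h(\cS)/\lambda+A)$ independent saving patches of size $K_1$.
\end{lemma}
\begin{proof}
For patch $j$, let $H_j$ count the halo points that it credits or whose sponsor it removes. Then $\sum_jH_j\le2h(\cS)$. By Lemma~\ref{lem:track}, a bounded family of these patches gives a move that increases $\Psi$ by at least $\sum_j(\theta\lambda-\kappa H_j)$. At most $4\kappa h(\cS)/(\theta\lambda)$ patches have $\kappa H_j>\theta\lambda/2$. More than $2A/\theta$ other patches would take $\Psi$ above $\Psi^*$.
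\end{proof}

\begin{lemma}[Exchange]\label{lem:exchange}
Let $q\le W/\lambda$ be the number of strong cut edges in Lemma~\ref{lem:atoms}. The atoms have integers $a_i$, with $|a_i|\le Kt(\delta,b)$, and reals $g_i$ such that $\sum_i a_i=s(\cO)-s(\cS)+q$ and
\[
\sum_i g_i\ge\cov(\cO)-\cov(\cS)-\gamma\lambda\big(\ell(\cO)-\ell(\cS)\big)+\kappa M_{\cS}-2\kappa h(\cS)-2W .
\]
If $K|I|\,t(\delta,b)\le t$, some move increases $s$ by at most $\sum_{i\in I}a_i$ and $U$ by at least $\sum_{i\in I}g_i$.
\end{lemma}
\begin{proof}
To \emph{switch} an atom, remove its $\cS$-cells and add its $\cO$-cells. For each strong cut edge at one of its $\cS$-cells, also add the $\cO$-end of that edge. Let $a_i$ be the number of added cells minus the number removed. Each piece contributes $O(\Delta)$ to $|a_i|$.

Let $P_i$ be the number of private points on the $\cO$-side of the atom minus the number on its $\cS$-side. Define $L_i$ likewise for large cells. Let $M_i$ be the atom's share of $M_{\cS}$, and let $W_i$ be the weight of the cut edges at its $\cS$-cells. Let $H_i$ count the halo points of $\cS$ that are sponsored in the atom or assigned to its $\cO$-cells. Put
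\[
g_i=P_i-\gamma\lambda L_i+\kappa M_i-\kappa H_i-2W_i .
\]
Switching the atoms in $I$ is a patch. The only shared points it can lose are in weak cut lenses. If a removed inner cell has no cut edge, its private points are within $2.92$ of added small centers. The term $2W_i$ pays for the weak cut lenses, the private points of the remaining inner cells, and the penalty on the extra cells. Apply Lemma~\ref{lem:track} and write $\cov+\kappa h=(1-\kappa)\cov+\kappa(\cov+h)$. Finally, $\sum_iH_i\le2h(\cS)$.
\end{proof}

Let $\psi^*$ be the maximum of $\psi$ over all solutions.

\begin{lemma}\label{lem:lagr}
If $\cS$ maximizes $\Psi$ in the pool, then $\Psi^*\ge\psi^*-2\kappa\sigma(\cS)$.
\end{lemma}
\begin{proof}
Let $\cO$ maximize $\psi$. It has no saving patch. By Lemmas~\ref{lem:structure}, \ref{lem:atoms} and~\ref{lem:regret}, with $b=K_1$ and small $\delta$, we may assume
\[
3W\le\kappa\big(\lambda\ell(\cS)+\lambda\ell(\cO)+M_{\cS}+h(\cS)\big).
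\]
Every atom has $g_i\le\lambda a_i$. Summing gives $\Psi^*\ge\psi^*+\gamma\lambda\ell(\cO)+\kappa M_{\cS}-\kappa h(\cS)-3W$. Now use $\kappa\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the final pool, and suppose that every member with $s\le k$ has $F<\opt$. Let $\cO$ be a solution with at most $k$ cells, all small, that covers $\opt$ points. Put $G=\psi^*-(\opt-\lambda k)\ge0$.

\emph{The slack is bounded.} By Lemmas~\ref{lem:mix} and~\ref{lem:lagr}, $F(\cM)\ge\opt+G+(c_0-2\kappa)\bar\sigma-C\lambda$. Taking $\kappa\le c_0/4$, we get $G,\bar\sigma\le C\lambda$. Let $\cS$ maximize $U$ among the members with $s\le k$. The second bound of Lemma~\ref{lem:mix} gives
\[
U(\cS)\ge\lambda k+\Psi^*-C\lambda\ge\opt-C\lambda .
\]
So $k-s(\cS)\le C$ and $\Psi(\cS)\ge\Psi^*-C\lambda$. Since $F-U=\gamma\lambda\ell+(1/100-\kappa)h$, also $\sigma(\cS)\le C\lambda$.

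Compare $\cS$ with $\cO$. By Lemma~\ref{lem:regret}, $\cS$ has at most $C$ independent saving patches. The solution $\cO$ has at most $G/(\theta\lambda)\le C$, since applying all of them cannot exceed $\psi^*$. Thus
\begin{equation}\label{eq:N}
N_{K_1}\le C+KM_{\cS}/\lambda .
\end{equation}

\emph{Balanced swaps.} Take any decomposition into atoms. We have $\sum_i a_i\le k-s(\cS)+q$. Set aside atoms with $a_i>0$ until their sum reaches $q$ or none is left. These are at most $q$ atoms, and each has $g_i\le\lambda a_i+C\lambda$. The remaining $a_i$, together with the number $s(\cS)-k$, have nonpositive sum.

Integers in $[-A,A]$ with nonpositive sum can be partitioned into groups of $O(A)$ elements with nonpositive sums. To find a group, take a negative element when the running sum is positive and a positive element otherwise. Either a running sum repeats, or the positive elements run out at a nonpositive sum.

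Each such group gives a move that keeps $s\le k$, so its $g_i$ sum to at most $0$. By Lemma~\ref{lem:exchange},
\begin{equation}\label{eq:final}
\opt+\kappa M_{\cS}\le\cov(\cS)+2\kappa h(\cS)+CW+\mathbf 1_{q>0}\,K\,t(\delta,b)\,\lambda ,
\end{equation}
where $C$ does not depend on $\delta$ or $b$.

First take $b=K_1$. By~\eqref{eq:N}, a small constant $\delta$ gives $CW\le\kappa M_{\cS}/2+C\lambda$. Since $F(\cS)<\opt$, inequality~\eqref{eq:final} yields $M_{\cS}\le C\lambda$. By~\eqref{eq:N}, all components of $\Gamma'$ now have a bounded number of pieces.

Apply~\eqref{eq:final} again, with $b$ equal to this bound. Now $q=0$ and $W\le\delta(M_{\cS}+h(\cS))$. For small $\delta$ we obtain $\opt\le\cov(\cS)+3\kappa h(\cS)\le F(\cS)$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:track}: Tracing a Line}\label{sec:track}

Let $u_1,\dots,u_r$ be a group, ordered so that no $u_i$ with $i<r$ is loose. By~\eqref{eq:straight} and the near tangency of $u_i$ and $v_i$, the \emph{entry lens} $X_{u_i}\cap X_{v_i}$ lies within $O(\sqrt\eta)$ of $e_i:=c_{u_i}-f_i$. Start the track at $u_r$ with a point of its entry lens. We show by backward induction that it visits $(u_i,z_i)$ with $|z_i-e_i|\le2\eta^{1/3}$.

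Given $z_{i+1}$, the point $y=3z_{i+1}-2c_{u_{i+1}}$ is within $O(\eta^{1/3})$ of $y_i$. It is at distance $1+o(1)$ from $c_{u_i}$ and at least $1.1-o(1)$ from every other small center of $\cS$. So the rule selects $u_i$, and its search window contains the entry lens.

The lens $X_{u_i}\cap X_{v_{i+1}}$ has no point within $3\eta^{1/4}$ of $e_i$. Otherwise $v_{i+1}$ would contain points near both $e_i$ and $y_i$. Then $c_{v_{i+1}}=c_{u_i}+o(1)$, and $u_{i+1}$ would be within $2.1$ of $u_i$. Hence all points counted by the rule are entry points or private points. The entry edge is strong, so the entry points outnumber the private ones. The chosen $z_i$ is therefore within $\eta^{1/3}$ of an entry point, completing the induction.

Each link position is thus within $o(1)$ of the center of the corresponding $\cO$-cell $v$. So $v$ is a candidate for this link, and all candidates lie in $B(c_v,1.03)$. These regions are disjoint because the cells $v$ are more than $2.1$ apart. The greedy choices therefore cover at least as many points as the cells $v$. A point within $2.92$ of $c_v$ is within $2.95$ of the chosen center. \qed

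\subsection{Proof of Lemma~\ref{lem:atoms}: Decomposition into Atoms}

Draw $\Gamma$ with straight edges between the centers, slightly perturbed into general position. Edges have length at most $4$, so each has a bounded number of crossings. An edge $uv$ between two line cells has none. Indeed, a crossing edge $u'v'$ would have small ends, and
\[
4.2<|c_u-c_{u'}|+|c_v-c_{v'}|\le|c_u-c_v|+|c_{u'}-c_{v'}|\le4 .
\]
Replace crossings by vertices and contract every line. The result is planar and has bounded degree.

In each component of $\Gamma'$ with at most $b$ pieces, change the weight of every strong edge to the total weight of the weak edges incident with the component. Give each segment of a subdivided edge the weight of that edge. The total weight is at most $Kb(\lambda N_b+M)$. Apply Theorem~\ref{thm:kpr} with parameter $\delta/(Kb)$, and cut each edge that loses a segment. Bounded degree and bounded distance give bounded component size.

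If a strong edge of a component with at most $b$ pieces was cut, restore it and cut the weak edges incident with that component instead. The component becomes an atom, and the cut weight does not increase. \qed

\subsection{Proof of Lemma~\ref{lem:mix}: Mixing Two Solutions}

Compare $\cS^-$ with $\cS^+$. A superscript $\Sigma$ denotes the sum over the two sides. By maximality, a unit disk contains at most $2\lambda$ points that a given side leaves uncovered. So every cell has at most $K\lambda$ private or sponsored points, and every edge has weight at most $K\lambda$.

\paragraph{Atoms}
Apply Lemma~\ref{lem:atoms} with $b=K_1$ and a small absolute constant $\delta$, and put $t_1=t(\delta,K_1)$. Then walk along each line, and cut a further edge whenever more than $\lambda/\kappa$ private or sponsored points have accumulated. This adds at most $2\kappa h^\Sigma/\lambda$ cuts. Each atom now consists of at most $2t_1$ subpaths of pieces and has at most $C\lambda$ private or sponsored points. By Lemmas~\ref{lem:structure} and~\ref{lem:regret}, the cut weight satisfies $W\le K\delta(\lambda\ell^\Sigma+M)+K\kappa h^\Sigma$.

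A halo point of one side is \emph{remote} if the other side assigns it to a cell outside the atom of its sponsor. Otherwise it is \emph{local}. Let $h_1$ and $h_2$ count local and remote points. A private point of an inner cell with no cut edge is local, so $M\le h_1^\Sigma+W$. Therefore
\begin{equation}\label{eq:W}
W\le K\delta(\lambda\ell^\Sigma+h_1^\Sigma)+K\kappa h^\Sigma .
\end{equation}

\paragraph{The Fractional Mixture}
Let $C_0$ be a large multiple of $t_1$. If $s(\cS^-)\ge k-C_0$, then $\cM=\cS^-$ satisfies the lemma. Otherwise let $q$ be the number of strong cut edges, and choose $\beta\in[0,1]$ with
\[
(1-\beta)s(\cS^-)+\beta s(\cS^+)+\min(\beta,1-\beta)\,q=k-C_0 .
\]
Bars denote averages with weights $1-\beta$ and $\beta$. Call the heavier side $0$ and the other side $1$, and put $\xi=\min(\beta,1-\beta)$.

A vector $x\in\{0,1\}^{\text{atoms}}$ defines a solution: start from side $0$ and switch the atoms with $x_i=1$, as in Lemma~\ref{lem:exchange}. Its numbers of cells and large cells are bounded above by affine functions $a(x)$ and $l(x)$. It covers at least $b(x)$ points, where the affine function $b$ counts the private points of the chosen sides and all shared points, less the weak cut lenses at removed cells. At the constant vector $\xi$,
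\[
a=k-C_0,\qquad l\le\bar\ell+\xi q,\qquad b\ge\overline{\cov}-\xi W .
\]
A local halo point of side $j$ is not counted in $b$, and is covered or in the halo, whenever its sponsor's atom takes side $j$. The same is true of a remote point if its owner's atom also takes side $j$.

\paragraph{Stars}
Fix the side $j$ that contributes more to $\bar h_2$. In each atom, remote points belong to at most $Kt_1$ cells, namely cells that are not inner or have a cut edge. Their sponsors lie in at most $Kt_1$ atoms. Draw an arc from the atom to the one sponsoring most of these points of side $j$, weighted by their number. A directed cut with a quarter of the arc weight can be found greedily. As out-degrees are at most one, its arcs form disjoint stars directed toward their centers. Treat the remaining atoms as stars without leaves.

Let $g(x)$ count the local halo points of the chosen sides, plus the arc weights of the leaves that take side $j$. This function is affine, and $g\ge\bar h_1+\bar h_2/(Kt_1)$ at the constant vector $\xi$. If the center of a star takes side $j$ whenever one of its leaves does, then $F\ge b+g/100$.

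Use one variable per star, and move from the constant vector to a vertex of the cube's slice on which $a,l,b,g$ are unchanged. At most four stars remain fractional. Put their centers on side $j$, and repeat the rounding on their leaves individually. Round the at most four remaining fractional atoms arbitrarily. In total, $a$ and $l$ change by at most $C_0$, and $b$ and $g$ by at most $C\lambda$. Let $\cM$ be the result, so $s(\cM)\le k$.

We have $\Psi^*=\overline{\cov}+\kappa\bar h-\lambda\bar s-\gamma\lambda\bar\ell$ and $\lambda k\le\lambda\bar s+\xi W+C\lambda$. Thus
\[
b-\lambda k\ge\Psi^*+\gamma\lambda\bar\ell-\kappa\bar h-2\xi W-C\lambda .
\]
Both averaging weights are at least $\xi$, so~\eqref{eq:W} gives $\xi W\le K\delta(\lambda\bar\ell+\bar h_1)+K\kappa\bar h$. Choose $\delta$ small compared with $\gamma$, then $c_0$ small compared with $\gamma$ and $1/t_1$, then $\kappa$ small compared with $c_0$. Adding $g/100$ proves the bound on $F$. Subtracting $\gamma\lambda l$ proves the bound on $U$. \qed

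\section{Proof of Lemma~\ref{lem:structure}: The Structure Theorem}\label{sec:structure}

In this section, adjacency and degrees refer to $\Gamma'$. Let $H$ be the bounded-degree graph obtained by contracting the pieces. We choose an absolute constant $T$, then $\theta$ small in terms of $T$, and put $\gamma=\theta/4$.

A ball $\cB$ of radius $T$ in $H$ is \emph{quiet} if two conditions hold. First, no bad cell is within Euclidean distance $10$ of a cell of $\cB$. Second, the private points of its inner cells and the weights of its incident weak edges total at most $\theta\lambda$.

\begin{lemma}\label{lem:local}
A quiet ball $\cB$ that is not a whole component has a saving patch of bounded size. The patch credits only private points of cells in $\cB$. Every cell it removes outside $\cB$ is within Euclidean distance $10$ of a cell of $\cB$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
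Let $K_1$ exceed the size of these patches and the number of pieces in a ball. In the components with more than $K_1$ pieces, choose $N_{K_1}/K$ disjoint balls.

Merging two small cells within distance $2-2\eps$ into a large one is a saving patch. Hence there are at most $K(\ell(\cS)+\ell(\cO)+r)$ bad cells. So at most $K(\ell(\cS)+\ell(\cO)+r+M/\lambda)$ of the balls fail to be quiet.

Each quiet ball gives a saving patch. A patch removes at most $K$ cells outside its ball, and each cell is close to at most $K$ balls. The conflicts among patches therefore form a graph whose subgraphs have bounded average degree. A $1/K$ fraction of the patches are independent and on one side, so there are at most $Kr$ quiet balls.
\end{proof}

We prove Lemma~\ref{lem:local} by contradiction. Assume that no such patch exists.

\subsection{Removing the Outliers from the Argument}

A \emph{shrink} is a patch that reduces the number of cells, covers the cores of the removed cells of $\cB$, and covers all other removed cells entirely. Each shrink below is assembled from a bounded number of connected subgraphs of $\cB$. A connected subgraph meets a line in at most two subpaths, so the size of the shrink is bounded in terms of $T$. Only leaves can have many points outside their cores. Thus a shrink that removes no leaf is saving.

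Suppose that $\cB$ contains a junction. Each leaf $x$ of $\cB$ is joined to a junction $w$ by a path of degree-$2$ cells. Say $w\in\cS$. Patch $\cO$ by replacing its cells on this path, including $x$ if $x\in\cO$, with the $\cS$-cells of the path other than $w$. Cover $w$ by pinning two of its other neighbors, using Lemma~\ref{lem:pin}(b). This patch is not saving. Therefore:
\begin{itemize}
\item if $x\in\cS$, the number of cells is unchanged, and $\pr(x)\le3\theta\lambda$;
\item if $x\in\cO$, one cell is saved, and $\pr(x)\ge(1-3\theta)\lambda$.
\end{itemize}
In the second case, \emph{pad} $\cS$ with a copy of the disk $x$, and assign the private points of $x$ to the copy. The copy is a new leaf, joined to $x$ by a strong edge. Do the same with the sides exchanged. Padding loses at most $3\theta\lambda$ of gain per leaf, and afterwards every leaf has at most $4\theta\lambda$ points outside its core.

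The number of leaves is bounded in terms of $T$. For small $\theta$, padding followed by any shrink is therefore saving. So we may assume that \emph{the padded solutions have no shrink}. In particular, cells of $\cB$ on the same side are more than $2-2\eps$ apart. We enlarge $\Delta$ to allow for the copies. If $\cB$ has no junction, we do not pad. In that case $\cB$ is a path, and Step 2 of Lemma~\ref{lem:path} already gives a contradiction without removing a leaf.

All cells considered below are well inside $\cB$, except for the helpers defined next. Every statement also holds with the sides exchanged.

\begin{lemma}\label{lem:thin}
Every cell has a neighbor that is not a junction.
\end{lemma}
\begin{proof}
Suppose all neighbors of $w$ are junctions. Remove $w$, and replace every cell $u$ at graph distance two from $w$ by $D_0(u,w)$. By Lemma~\ref{lem:pin}(c), this is a shrink.
\end{proof}

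\subsection{Passable Paths Are Short}

A path $v_1u_1\cdots u_rv_{r+1}$ with $u_i\in\cS$ is \emph{passable} if no two consecutive $u_i$ are junctions and $Y_i\subseteq B(c_{v_{i+1}},1+\tau)$ for all $i$, in both directions of the path.

The inclusions are automatic at cells of degree $2$. At a junction $u_i$, both hold as soon as $Y_i$ meets $X_{v_{i+1}}$. The forward one holds because $Y_i$ has diameter $O(\sqrt\eps)$. If the backward set is nonempty, Lemma~\ref{lem:pin}(a) makes $v_{i+1}$ nearly tangent to $u_i$, necessarily within $O(\sqrt\eps)$ of $y_i$. The backward set is then within $O(\sqrt\eps)$ of $c_{u_i}-f_i$, and hence of the disk $v_i$.

Let $j<i$, where $j=0$ or $u_j$ is not a junction. The family $\Flip(j,i)$ has one disk for each $p\in(j,i]$. It is $D_p$ if $p=i$ or $u_p$ is a junction. Otherwise it is a large disk containing $B(c_{v_p},1+\tau)$ if $u_{p-1}$ is a junction, and it is $v_p$ itself if not. These disks cover $v_{j+1},\dots,v_i$ and the cores of $u_{j+1},\dots,u_i$, except possibly $Y_i$.

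An index $i>j$ is a \emph{stop} for $j$ if $\Flip(j,i)$ covers $Y_i$, or if some small $\cS$-cell $a\notin\{u_j,\dots,u_i\}$ has $|c_a-y_i|\le3-\eta$. In the second case $a$ is the \emph{helper}, and one disk of radius $R$ covers $a\cup Y_i$, because $\sqrt\tau=o(\eta)$.

An index $i<r$ is a \emph{forward event} if $u_i$ is loose, if another small $\cS$-cell is within $2.1$ of $u_i$, or if $v_{i+1}$ is a junction. Backward events and stops are defined on the reversed path.

\begin{lemma}\label{lem:stop}
On a passable path, let $i\ge j+2$ be a forward event, where $u_j$ is not a junction. Suppose $u_j,u_{j+1}$ are farther than $5$ from $u_i$. Then $j$ has a stop in $(j,i]$. Its helper, if any, is within $5$ of $u_i$, and is $u_i$, $u_{i+1}$, or not a line cell.
\end{lemma}
\begin{proof}
Suppose there is no such stop. Then $Y_p\ne\emptyset$ for all $p\in(j,i]$. Neither $u_i$ nor $u_{i-1}$ is loose. More generally, $u_{p-1}$ is not loose if $j+2\le p\le i$ and $u_p$ is within $5$ of $u_i$ and is not a line cell. We apply~\eqref{eq:straight} at these indices.

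\emph{A cell $a$ is within $2.1$ of $u_i$.} For $|x|\le2.1$ and a unit vector $f$, we have $3|x-f|^2+|x+3f|^2=4|x|^2+12$. So $|x-f|>3-\eta$ implies $|x+3f|<2$. Hence $c_a$ is within $3-\eta$ of $y_i$ or $y_{i-1}$. This gives a stop unless $a=u_p$ with $j+2\le p<i$. In that case the same calculation shows that $u_i$ is a helper at $p$ or $p-1$.

\emph{The cell $v=v_{i+1}$ is a junction.} Put $e=f_{i+1}$. Up to $o(1)$, we have $y_i=c_v-e$ and $c_{u_{i+1}}=c_v+2e$. Let $a$ be a third neighbor of $v$ and put $x=c_a-c_v$. From $|x|\le2$ and $|x-2e|\ge2-o(1)$ we get $|x+e|^2\le7+o(1)$. So $a$ is a helper at $i$, unless $a=u_p$ with $j+2\le p<i$.

In the latter case $u_p$ is a junction. Put the origin at $c_a$, and let $c=c_v$ and $f=f_p$. Up to $o(1)$, we have $y_p=f$ and $y_{p-1}=-3f$, and $D_p$ is centered at $-f$. The four alternatives of Lemma~\ref{lem:plane} say, in order, that $u_{i+1}$ is a helper at $p-1$, that $u_{i+1}$ is a helper at $p$, that $u_i$ is a helper at $p$, and that $Y_i\subseteq D_p$. Each gives a stop.
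\end{proof}

\begin{lemma}\label{lem:path}
There is a constant $T_0$, independent of $T$, such that every passable path meets fewer than $T_0$ pieces.
\end{lemma}
\begin{proof}
\emph{Step 1.} For each $L$ there is $P(L)$ with this property: a passable path meets fewer than $P(L)$ pieces if every $L$ consecutive pieces on it contain both a forward and a backward event.

Suppose the path is very long, and fix its first backward event $i^-$. After it, take $\Delta+1$ consecutive stretches with rapidly growing numbers of pieces. One stretch has no $\cS$-cell within $10$ of $u_{i^-}$. Let $u_j$ be its second or third $\cS$-cell, chosen not to be a junction.

Mark $u_{i^-},u_j,u_{j+1}$ and every $\cS$-cell between them that is not a line cell. The number of marks is bounded by the lengths of the earlier stretches, plus a constant. Each mark is within $10$ of at most $\Delta$ cells of $\cS$. So the stretch contains a forward event $i^+\ge j+2$ farther than $10$ from all marks.

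Lemma~\ref{lem:stop} gives a stop for $j$ in each direction. The backward helper is within $5$ of $u_{i^-}$, so it is outside the stretch. The forward helper is not among $u_{i^-},\dots,u_j$, by the choice of marks, and the two helpers are distinct. Remove the $\cS$-cells from one stop to the other, add the two flips, and enlarge the helpers. This removes one more cell than it adds and is a shrink, a contradiction.

\emph{Step 2.} Paths of degree-$2$ cells meet a bounded number of pieces. Such a path is passable for both sides. Away from its ends, a cell that is not a line cell has a cell of its own side within $2.1$, and so is an event in both directions. Two consecutive lines cannot be merged, so for one side their union contains loose cells in both directions. Thus, away from the ends, any five consecutive pieces contain events in both directions for one side.

Put $L=P(5)$. If $L$ consecutive pieces lacked such events for $\cS$, they would contradict Step 1 for $\cO$. Step 1 for $\cS$ now gives the bound $P(L)+O(1)$.

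\emph{Step 3.} A path with $\Delta+3$ junctions in $\cS$ has a junction in $\cO$. Otherwise, fix a third neighbor for each of its $\cS$-junctions except the first and last. These neighbors are not interior cells of the path, whose $\cO$-cells have degree $2$. By the degree bound, two consecutive junctions $a,a'$ have distinct third neighbors. Replace the $\cO$-cells between $a$ and $a'$ by the $\cS$-cells strictly between them, which are one fewer. Cover each of $a,a'$ by pinning its third neighbor and its outer neighbor on the path. These four cells are distinct, so this is a shrink of $\cO$.

By Steps 2 and 3, junctions of $\cO$ occur with bounded gaps along any path. Each gives an event in both directions. Apply Step 1.
\end{proof}

\subsection{Following a Matching}

\begin{lemma}\label{lem:closure}
Let $w\in\cS$, and let $Z$ be a subset of its core, equal to the whole core unless $w$ is a junction. Let $Q\subseteq\cO$. Let $\mu$ be an injective partial map from $\cO\setminus Q$ to $\cS\setminus\{w\}$ that sends cells to neighbors. Then one of the following holds.
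\begin{enumerate}
\item[(i)] Some patch removes $w$, reduces the number of cells, and covers the cores of all removed cells, except for points of cells in $Q$ and points of $X_w\setminus Z$. Each other removed cell is adjacent to a cell in the domain of $\mu$.
\item[(ii)] There is a path $w=u_1,v_2,u_2,\dots,u_r,v_{r+1}$ with $u_i=\mu(v_i)$ and $v_{r+1}\notin Q\cup\operatorname{dom}\mu$. No two consecutive $u_i$ are junctions, $X_{v_2}$ meets $Z$, and $Y_i$ meets $X_{v_{i+1}}$ for each junction $u_i$ with $i\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each junction $v\in\cO$, fix a neighbor $\pi(v)$ that is not a junction. By Lemma~\ref{lem:thin}, $\pi(v)$ exists and is adjacent to no other junction.

We grow a tree rooted at $w$, whose $\cS$-cells have \emph{demands}. The demand of $w$ is $Z$. The demand of $u=\mu(v)$ is its core if $u$ is not a junction, and its core minus $D_0(v,u)$ otherwise. A cell $v\notin Q$ outside the tree is \emph{requested} if $X_v$ meets a demand.

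Add a requested $v\in\operatorname{dom}\mu$, with $\mu(v)$ as its child, if $v$ is not a junction, if $\pi(v)$ is in the tree, or if $\pi(v)=\mu(v)$. In the second case make $\pi(v)$ its parent. Otherwise use any cell whose demand it meets. The parent and child of $v$ are never both junctions, by this rule and Lemma~\ref{lem:thin}. If a cell outside $\operatorname{dom}\mu$ is ever requested, the tree gives (ii).

Otherwise, run until nothing can be added. Remove the $\cS$-cells of the tree. Add each of its $\cO$-cells $v$, pinned toward $\mu(v)$ if that cell is a junction. This saves one cell. Every remaining requested $v$ is a junction with two distinct neighbors $\mu(v),\pi(v)$ outside the tree. These pairs are disjoint for different $v$. Pin them toward $v$ and apply Lemma~\ref{lem:pin}(b) to obtain (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put $T_1=T_0+5$ and $T=10T_1$. Let $\cB_j$ be the ball of radius $jT_1$ concentric with $\cB$. Distances in this proof are in $H$.

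\emph{Tight sets.} Every set $V$ of $\cO$-cells in $\cB_9$ has at least $|V|$ neighbors. Otherwise, replacing a minimal violating set by its neighborhood $N(V)$ is a shrink. Call $V$ \emph{tight} if $|N(V)|=|V|$. By submodularity, unions of tight sets are tight.

Let $w\in\cS$ lie in $\cB_8$. The $\cO$-cells within distance $T_1-1$ of $w$ cannot be matched into $\cS\setminus\{w\}$. If they could, Lemma~\ref{lem:closure}, with $Q=\emptyset$ and $Z$ the whole core, would give a shrink or a passable path contradicting Lemma~\ref{lem:path}. By Hall's theorem, $w\in N(V)$ for a tight set $V$ such that $V\cup N(V)$ is within distance $T_1$ of $w$.

Let $V^*$ be the union of these sets, and match it perfectly with $N(V^*)$. It contains every $\cO$-cell of $\cB_7$, since all neighbors of such a cell are in $N(V^*)$. Form the Dulmage--Mendelsohn digraph~\cite{DM} on matched pairs: an arc goes from $(v,u)$ to $(v',u')$ when $v$ is adjacent to $u'$. Call its strong components \emph{blocks}.

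Tight sets are closed under arcs. So every descendant of a pair whose $\cS$-cell lies in $\cB_8$ is within distance $T_1$ of that cell. Following arcs backwards, the ancestors of a pair in $\cB_5$ stay within distance $T_1+1$ of it. In particular, everything used below lies in $\cB_7$.

For a block meeting $\cB_2$, we may replace the $\cS$-cells of all its proper ancestors by their partners. This preserves the number of cells and covers all their cores. Symmetrically, we may replace the $\cO$-cells of its proper descendants by their partners.

\emph{Such a block has at most one incoming edge.} Suppose that $vu$ and $v^*u^*$ are distinct edges, with $u,u^*\in\cS$ in the block and $v,v^*$ outside it. Replace the ancestors, and let $Q$ be their $\cO$-cells. If $u=u^*$, pins of $v$ and $v^*$ cover $u$, giving a shrink. If $v=v^*$, the symmetric argument at the block of $v$ gives a shrink of $\cO$. So assume all four cells are distinct.

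Shift the matching along a directed path in the block from the pair of $u$ to the pair of $u^*$. This frees $u$, and leaves only the old partner of $u^*$ unmatched. Let $\mu$ be the restriction of the new matching to the $\cO$-cells of the block that are not adjacent to $u^*$. Apply Lemma~\ref{lem:closure} to $w=u$. If $u$ is a junction, replace $v$ by $D_0(v,u)$ and let $Z$ be the part of the core of $u$ outside this pin.

Outcome (i) is a shrink. In outcome (ii), putting $v_1=v$ gives a passable path that avoids $u^*$ and ends at a neighbor $v_{r+1}$ of $u^*$. Use $\Flip(0,r)$, the pin $D_\tau(v_{r+1},u^*)$, which covers $Y_r$, and the pin $D_0(v^*,u^*)$. The last two disks cover $u^*$. The cells $v$ and $v^*$ were already present, so we add $r$ cells and remove $u_1,\dots,u_r,u^*$. This is again a shrink.

By symmetry, the block also has at most one outgoing edge. Take a shortest path from the center of $\cB$ to a cell at distance $2T_1$. It must cross successive blocks in a consistent direction. So the pair at one end is a descendant of the pair at the other, and the ends are within distance $T_1+1$. This contradiction proves the lemma.
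\end{proof}

\end{document}
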